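\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Valuations on manifolds and arbitrary smooth maps.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\eps{\varepsilon}
\def\ca{\mathcal{A}}
\def\cm{\mathcal{M}}
\def\cp{\mathcal{P}}
\def\cf{\mathcal{F}}
\def\vi{V^{\infty}}
\def\vic{V^{\infty}_c}
\def\vmi{V^{-\infty}}
\def\One{\mathbf{1}}
\def\qed{ Q.E.D.\medskip}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Pull-back and push-forward of valuations on manifolds have been available for immersions and submersions, and transversality was needed in order to compose these operations or to multiply their results. We show that, starting from smooth valuations, no assumption on the maps is needed. A product of pull-backs of smooth valuations extends by continuity from immersions to all smooth maps. On an $m$-dimensional manifold and in filtration degree $k\geq 1$ it extends to maps of class $C^{m-k+1}$. This is the exponent of Sard's theorem, and it is sharp. As a result, smooth valuations generate a contravariant functor from manifolds and all smooth maps to commutative algebras. A dual covariant functor contains the constructible functions and carries their direct image over from the real analytic category to the smooth one. The proof is based on an endpoint inequality for Jacobians.
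\end{abstract}

\tableofcontents

\section{Introduction.}
\setcounter{subsection}{1}

Smooth measures, the Euler characteristic and the intrinsic volumes of a Riemannian metric are finitely additive functionals on subsets of a manifold $X$. They all belong to the space $\vi(X)$ of smooth valuations, whose theory was built by Alesker \cite{part1}, \cite{part2}, \cite{part4} and by Alesker and Fu \cite{part3}. This space is a commutative algebra with unit $\chi$, and it has a filtration
$$\vi(X)=W_0(X)\supset W_1(X)\supset\dots\supset W_m(X),\qquad m=\dim X.$$
The selfduality theorem of \cite{part4} embeds it in the space $\vmi(X)=\vic(X)^*$ of generalized valuations. When $X$ is real analytic, \cite{part4} also gives an embedding $\Xi$ of the constructible functions into $\vmi(X)$.

Constructible functions owe much of their usefulness to the fact that they can be pulled back along every analytic map and pushed forward along every proper one. The corresponding calculus of valuations has remained partial. In \cite{alesker-intgeo} Alesker constructed both operations for immersions and for submersions. The pull-back of a smooth valuation under a submersion is in general only a generalized valuation. Further restrictions, products and push-forwards were then defined under conditions on wave fronts \cite{alesker-intgeo}, \cite{alesker-bernig}. The expectation stated in \cite{alesker-notes} is that the operations should extend to generic smooth maps, as partially defined operators. The recent comparison with constructible functions by Bernig and Lebovici \cite{bernig-lebovici} also concerns immersions and submersions, under transversality hypotheses.

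The first main result of this article removes all conditions on the maps.

\begin{theorem}\label{main}
There is a unique rule which assigns to smooth maps $f_i\colon X\to Y_i$ and valuations $\phi_i\in\vi(Y_i)$, $i=1,\dots,s$, a generalized valuation
\begin{equation}\label{monomial}
f_1^*\phi_1\cdots f_s^*\phi_s\in\vmi(X)
\end{equation}
and has the following properties.

(1) If all $f_i$ are immersions, then (\ref{monomial}) is the product of the usual pull-backs.

(2) If $f_i=j\circ f_i'$ with $j$ an immersion, then the pair $(f_i,\phi_i)$ may be replaced by $(f_i',j^*\phi_i)$.

(3) The element (\ref{monomial}) depends continuously on $(f_1,\dots,f_s)$ in the $C^\infty$-topology.

This rule is multilinear in the $\phi_i$ and jointly continuous in all its arguments. Suppose that $\phi_i\in W_{k_i}(Y_i)$ and $k=\sum k_i\leq m=\dim X$. Then (\ref{monomial}) extends continuously to maps of class $C^{m-k+1}$ if $k\geq1$, and to maps of class $C^m$ if $k=0$.
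\end{theorem}

This is proved in Section \ref{S-products}. The exponent $m-k+1$ is that of Sard's theorem for maps $\RR^m\to\RR^k$. It cannot be replaced by any smaller H\"older exponent (Theorem \ref{sharp}).

Let $\ca(X)\subset\vmi(X)$ be the linear span of the elements (\ref{monomial}), and let $\ca_c(X)$ consist of its compactly supported elements. The second main result says that the operations can be iterated freely.

\begin{theorem}\label{functor}
(1) $\ca(X)$ is a commutative algebra with $\vi(X)$ as a subalgebra. Every smooth map $g\colon X\to Y$ induces a homomorphism $g^*\colon\ca(Y)\to\ca(X)$, and $(h\circ g)^*=g^*\circ h^*$.

(2) For $a\in\ca_c(X)$ define $g_*a\in\vmi_c(Y)$ by $\langle g_*a,\phi\rangle=\int a\cdot g^*\phi$. Let $\cm(Y)$ be the span of these elements, taken over all $X$, $g$, $a$. Then $\cm(Y)$ is an $\ca(Y)$-module. Every smooth map $h\colon Y\to Y'$ induces a linear map $h_*\colon\cm(Y)\to\cm(Y')$, and
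$$(h\circ g)_*=h_*\circ g_*,\qquad h_*(h^*b\cdot z)=b\cdot h_*z\quad\mbox{for } b\in\ca(Y'),\ z\in\cm(Y).$$
\end{theorem}

On smooth valuations these operations agree with those of \cite{alesker-intgeo} for immersions and submersions. The third main result connects them with constructible functions.

\begin{theorem}\label{constr}
Let $X$ be real analytic and let $\beta$ be a compactly supported constructible function. Then $\Xi(\beta)\in\cm(X)$, and $g_*\Xi(\beta)=\Xi(g_*\beta)$ for every real analytic map $g\colon X\to Y$. On any smooth manifold $X$, the space $\cm(X)$ contains the generalized valuations defined by compact submanifolds with corners.
\end{theorem}

Thus a smooth valuation can be integrated over any smooth singular simplex, as a differential form can. For a smooth map $f$ of a closed manifold, $f_*\chi$ takes the place of the function $y\mapsto\chi(f^{-1}(y))$. That function may be unbounded, and it is not defined at all points. In Section \ref{S-appl} we deduce the principal kinematic formula for arbitrary smooth maps. We also show that the $k$-th intrinsic volume of an immersed closed $m$-manifold is bounded in terms of the $C^{m-k+1}$-norm of any parametrization, with no lower bound on the induced metric.

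The usual way to prove convergence of valuations is to bound the masses of the normal cycles; see Fu \cite{fu-94}, and Cohen-Steiner and Commaret \cite{cohen-commaret} for a recent general result. No such bound exists here, as one sees from a smooth function on the circle with infinitely many extrema. Instead we write (\ref{monomial}) as an integral which involves only the point values and the Rumin differentials of the $\phi_i$. For identity maps this integral is a variant of formulas of Bernig \cite{bernig-quat} and of Alesker and Bernig \cite{alesker-bernig}. Its absolute convergence for all maps comes down to the inequality
$$\int_{[0,1]^d\cap\{v\neq0\}}\frac{|\det Dv|}{|v|^{d-1}}\,dx\leq C\|v\|_{C^d},\qquad v\colon[0,1]^d\to\RR^d .$$
We prove it by combining Taylor approximation on small cubes with B\'ezout's theorem. This method is due to Yomdin \cite{yomdin-83}, who used it to bound the Betti numbers of regular fibers of sufficiently smooth maps \cite{yomdin-85}; see also \cite{coarse} for a dyadic version. To reach the endpoint we add a packing argument. The algebraic properties of the integral follow from a Crofton formula. The interpretation of products through such formulas is taken from \cite{part3} and \cite{fu-intersection}.

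\section{Background.}\label{S-back}
This section collects known material. Subsection \ref{notation} fixes notation and signs. Subsection \ref{valuations} lists the properties of valuations that we use, and Subsection \ref{round} describes a dense family of them.

\subsection{Notation.}\label{notation}

$\bullet$ Manifolds are smooth and have no boundary. We assume that their dimension is positive, since points require only trivial changes. Spaces of maps carry the topology of $C^r$-convergence on compact sets.

$\bullet$ $\cp(X)$ is the family of compact submanifolds with corners, and $\pi\colon\PP_X\to X$ is the cosphere bundle.

$\bullet$ The normal cycle $N(P)\subset\PP_X$ is formed by the outer conormals, and $\pi_*N(P)=\partial P$ for a domain $P$. The characteristic cycle $CC(P)\subset T^*X$ is formed by the inner conormals, and its part in the zero section is oriented as $X$.

$\bullet$ Forms representing valuations are twisted by the orientation bundle of the base. We compute in oriented charts and omit the twist.

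$\bullet$ The total space of a vector bundle is oriented with the base first. A current $S$ is identified with a generalized form by $\langle S,\Psi\rangle=\int\Psi\wedge S$.

$\bullet$ A form on a bundle over $X$ has {\itshape horizontal degree at least $k$} if it lies in the $k$-th power of the ideal generated by the 1-forms on $X$.

Let $P=\{g_1\geq0,\dots,g_s\geq0\}\subset X$, where at each point the differentials of those $g_i$ which vanish there are linearly independent. Let $H$ be the Heaviside function. On $X\times\RR^s$ put
$$S_i=d\big(H(g_i)H(t_i)\big)=H(g_i)\delta(t_i)dt_i+H(t_i)\delta(g_i)dg_i$$
and $\Lambda(x,t)=\sum t_i\,dg_i(x)\in T^*X$. Then
\begin{equation}\label{cc}
CC(P)=\Lambda_*(S_1\wedge\dots\wedge S_s).
\end{equation}
Indeed, the right hand side is a cycle, it consists of the smooth pieces of $CC(P)$ with multiplicities $\pm1$, and it has the correct orientation over the interior of $P$.

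\subsection{Smooth and generalized valuations.}\label{valuations}

We refer to \cite{part2} and \cite{part4} for the next three paragraphs. A smooth valuation on an $n$-manifold $Y$ is a functional on $\cp(Y)$ of the form
\begin{equation}\label{forms}
\phi(P)=\int_{N(P)}\omega+\int_P\theta,\qquad \omega\in\Omega^{n-1}(\PP_Y),\ \theta\in\Omega^n(Y).
\end{equation}
Equivalently, $\phi(P)=\int_{CC(P)}\Psi$ for an $n$-form $\Psi$ on $T^*Y$ whose support is proper over $Y$. The space $\vi(Y)$ has the quotient topology. One has $\phi\in W_k(Y)$ if and only if $\Psi$ can be chosen of horizontal degree at least $k$, and then $\omega$ can be so chosen as well. Put $c_\phi(y)=\phi(\{y\})$. This function is smooth, and it vanishes identically exactly when $\phi\in W_1(Y)$.

The space $\vic(Y)$ is the quotient of the space of compactly supported forms $\Psi$ (\cite{part4}, Lemma 2.1.1 and Subsection 8.1). For $\psi\in\vic(Y)$ the number $\psi(P)=\int_{CC(P)}\Psi$ is well defined for all closed, possibly non-compact, submanifolds with corners.

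Generalized valuations carry the weak topology and form a sheaf of modules over smooth valuations, with separately continuous multiplication. Those with compact support form the dual of $\vi(Y)$, and $\int z=\langle z,\chi\rangle$. The algebra $\vi(Y)$ has partitions of unity (\cite{part4}, Sections 6 and 7).

For an immersion $j$ the restriction $j^*$ is a continuous homomorphism of algebras of smooth valuations (\cite{alesker-intgeo}, Subsection 3.1). If $j$ is a closed embedding, then $j^*$ maps $W_k$ onto $W_k$. To see this, split a representing form $\Psi$ by a partition of unity. In coordinates $(y,z)$ in which the submanifold is $z=0$, extend each piece as $\pm\rho(z,\zeta)\Psi\wedge d\zeta$. Here $\zeta$ is dual to $z$, and $\rho$ is a bump function with $\int\rho(0,\zeta)d\zeta=1$.

For a submersion $g\colon X\to Y$ and $\psi\in\vic(X)$, the formula $(g_!\psi)(P)=\psi(g^{-1}P)$ defines $g_!\psi\in\vic(Y)$; compare \cite{alesker-intgeo}, Subsection 3.2. A representing form is obtained by restricting $\Psi$ to $g^*T^*Y\subset T^*X$ and integrating along the fibers of $g$.

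Let $\alpha$ be a contact form on $\PP_Y$. A form is {\itshape vertical} if it is divisible by $\alpha$. The Rumin differential \cite{rumin} of $\omega\in\Omega^{n-1}(\PP_Y)$ is $D\omega=d(\omega+\alpha\wedge\eta)$, where $\alpha\wedge\eta$ is the unique vertical form which makes the result vertical. By Theorem 1 of Bernig and Br\"ocker \cite{bernig-brocker}, the closed vertical $n$-form
$$T_\phi:=D\omega+\pi^*\theta$$
depends only on the valuation (\ref{forms}). It is linear and continuous in $\phi$. We use the same symbol for its pull-back to the complement of the zero section in $T^*Y$.

\subsection{Valuations defined by convex bodies.}\label{round}

Call a convex body $A\subset\RR^n$ {\itshape round} if its boundary is smooth and positively curved. Let $h_A$ be its support function and put $e_A(x,\xi)=x+\nabla h_A(\xi)$. For a smooth density $\mu=d\kappa$ let $\phi_{A,\mu}$ be the valuation (\ref{forms}) with $\omega=e_A^*\kappa$ and $\theta=0$. Then $\phi_{A,\mu}(K)=\mu(K+A)$ for convex $K$.

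{\itshape These valuations span a dense subspace of $\vi(\RR^n)$.} Indeed, by Corollary 3.1.7 of \cite{part1} the derivatives of $\mu(\,\cdot\,+\sum\lambda_iA_i)$ at $\lambda=0$ do so. The representing forms are smooth in $\lambda$, so these derivatives are limits of difference quotients with all $\lambda_i>0$.

For $\psi\in\vi(\RR^n)$ and convex compact $K$ one has
\begin{equation}\label{convex-product}
(\psi\cdot\phi_{A,\mu})(K)=\int\psi\big(K\cap(y-A)\big)\,d\mu(y).
\end{equation}
For $\psi=\phi_{B,\nu}$ this is Fubini's theorem applied to the formula $(\mu\boxtimes\nu)(\Delta K+A\times B)$ for the product \cite{part1}, where $\Delta$ is the diagonal map. The general case follows by density.

Since $\xi\cdot de_A=\xi\cdot dx$, the form $e_A^*\mu$ is vertical. Hence for $\phi=\phi_{A,\mu}$
\begin{equation}\label{round-data}
c_\phi(x)=\int\One_{y-A}(x)\,d\mu(y),\qquad T_\phi=e_A^*\mu .
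\end{equation}
The fiber $e_A^{-1}(y)$ is the part of $CC(y-A)$ outside the zero section. As a current this part equals $e_A^*\delta_y$, where $\delta_y$ is the Dirac $n$-form. The sign agrees with (\ref{cc}) because the Hessian of $h_A$ is positive on $\xi^\perp$.

\section{An inequality for Jacobians.}\label{S-ineq}
This section contains the analysis needed in the article. Subsection \ref{ineq} proves the inequality. Subsection \ref{fibers} puts it in the form used later.

\subsection{The inequality.}\label{ineq}

\begin{theorem}\label{jacobian}
Let $1\leq d\leq m$ and $u\in C^d([0,1]^m,\RR^n)$. Let $o(t)$ be the largest oscillation, on a cube of side $t$, of a derivative of order $d$ of a component of $u$. Then for every $\eps>0$ and every integer $N\geq1$
$$\int_{\{0<|u|\leq\eps\}}\frac{|\wedge^dDu|}{|u|^{d-1}}\,dx\leq C(m,n)\big(N^d\eps+o(1/N)\big).$$
\end{theorem}

Call $v\in C^d([0,1]^d,\RR^d)$ {\itshape normalized} if all derivatives of order $d$ of its components have oscillation at most 1. In the next two lemmas the constants depend only on $d$.

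\begin{lemma}\label{local}
If $v$ is normalized, then
$$\sup|Dv|\leq C(1+\sup|v|),\qquad \int_{\{|v|\leq1\}}|\det Dv|\leq C .$$
\end{lemma}
{\bf Proof.} The Taylor polynomial $\Pi$ of $v$ of degree $d$ at the origin satisfies $\|v-\Pi\|_{C^1}\leq C$. The first estimate follows, because all norms on polynomials of degree at most $d$ are equivalent.

Expanding the determinant, we bound $|\det Dv|$ by a constant times the sum of the absolute values of all minors of $D\Pi$, the empty minor being 1. The minor with rows $I$ and columns $K$ is, up to sign, the Jacobian of the polynomial map $x\mapsto(\Pi_I(x),x_{K^c})$. On the set $\{|v|\leq1\}$ this map takes values in a ball of radius $C$. By B\'ezout's theorem each value has at most $d^d$ non-degenerate preimages. The area formula gives the second estimate. \qed

\begin{lemma}\label{packing}
If $v$ is normalized, then for every $\eps>0$
$$\int_{\{0<|v|\leq\eps\}}|\det Dv|\,|v|^{1-d}\leq C(1+\eps).$$
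\end{lemma}
{\bf Proof.} For $\lambda\geq1$ the map $v/\lambda$ is normalized. By Lemma \ref{local} the shell $\{\lambda/2<|v|\leq\lambda\}$ contributes at most $C\lambda$. Summing over dyadic shells, we see that $\{1<|v|\leq\eps\}$ contributes at most $C\eps$.

It remains to treat $\{0<|v|\leq1\}$. For a closed dyadic cube $Q\subset[0,1]^d$ of side $\rho$ put
$$E_Q=\{x\in Q:\ (\rho/2)^d<|v(x)|\leq\rho^d\}.$$
These sets cover $\{0<|v|\leq1\}$. Call $Q$ {\itshape active} if $E_Q\neq\emptyset$. If $x_Q$ is the lowest vertex of $Q$, then $v_Q(z)=\rho^{-d}v(x_Q+\rho z)$ is normalized. Hence Lemma \ref{local} gives
$$\int_{E_Q}|\det Dv|\,|v|^{1-d}\leq C\rho^{d(1-d)}\rho^{d^2}=C|Q|.$$
So it is enough to bound the sum of the volumes of all active cubes.

Let $Q$ be active. Then $S=\sup|v_Q|\geq2^{-d}$, so $\sup|Dv_Q|\leq CS$ by Lemma \ref{local}. Therefore $|v_Q|\geq S/2$ within a fixed distance of a maximum point. It follows that, for an integer $b=b(d)\geq3$, there is a dyadic cube $Q'\subset Q$ of side $2^{-b}\rho$ on which
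$$|v|\geq2^{-d-1}\rho^d.$$
Let $R$ be an active cube of side at most $2^{-b}\rho$. It contains a point where $|v|\leq2^{-bd}\rho^d<2^{-d-1}\rho^d$, so $R\not\subset Q'$. Both cubes are dyadic and $R$ is not larger than $Q'$, hence their interiors are disjoint. Consequently the cubes $Q'$ have disjoint interiors as $Q$ runs over the active cubes whose generation lies in a fixed residue class modulo $b$. This gives $\sum|Q|\leq b\,2^{bd}$. \qed

{\bf Proof} of Theorem \ref{jacobian}. Assume first that $m=n=d$. The integrand is homogeneous of degree one in $u$, so Lemma \ref{packing} yields the bound $C(\eps+o(1))$. Divide the cube into $N^d$ equal cubes and rescale each of them to unit size. This leaves the integrals unchanged, and the oscillations become at most $N^{-d}o(1/N)$. Adding the $N^d$ estimates proves the claim.

In general $|\wedge^dDu|$ is at most the sum of the absolute values of the $d\times d$ minors. For the minor with rows $I$ and columns $K$, fix the variables outside $K$ and let $v=u_I$. Then $|v|\leq|u|$, and the minor vanishes almost everywhere on $\{v=0\}$. Apply the first case to $v$ and integrate over the remaining variables. \qed

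\subsection{Conormal bundles of the fibers of a map.}\label{fibers}

Let $Q\subset\RR^m$ be a closed cube, and let $\Psi$ be a smooth $m$-form on $T^*\RR^m$ with compact support lying over $Q$. For $h\colon Q\to\RR^l$, $1\leq l\leq m$, put
$$u=dh_1\wedge\dots\wedge dh_l,\qquad G_h(x,\eta)=\Big(x,\sum_a\eta_a\,dh_a(x)\Big),\qquad \Theta(h)=G_h^*\Psi\wedge u .$$
Thus $\Theta(h)$ is a form of top degree on $Q\times\RR^l$. It involves two derivatives of $h$ if $l<m$, and only one if $l=m$. Its support may be unbounded in $\eta$ near the critical points of $h$.

\begin{proposition}\label{theta}
The map $h\mapsto\Theta(h)$ is continuous from $C^{m-l+1}(Q,\RR^l)$ to $L^1(Q\times\RR^l)$. For $\Psi$ supported in a fixed compact set and $h$ in a bounded set, $\|\Theta(h)\|_{L^1}\leq C\sup|\Psi|$.
\end{proposition}
{\bf Proof.} The form $\Theta(h)$ vanishes over $\{u=0\}$. We claim that at the other points
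\begin{equation}\label{pointwise}
\int_{\RR^l}|\Theta(h)|(x,\eta)\,d\eta\leq C\sup|\Psi|\sum_{d=0}^{m-l}\frac{|\wedge^dDu(x)|}{|u(x)|^{d-1}},
\end{equation}
where $|\wedge^0Du|=1$. For $l=m$ this is the change of variables $\eta\mapsto\sum\eta_adh_a$.

Let $l<m$. The map $\gamma=u/|u|$ takes values in the Grassmannian of oriented $l$-planes. Cover the Grassmannian by finitely many open sets carrying orthonormal frames $e_1,\dots,e_l$ with bounded derivatives. Near $x$ introduce new fiber coordinates $z$ by
$$\sum\eta_a\,dh_a=\sum z_a\,e_a(\gamma).$$
This does not change the fiber integral of the absolute value of a top degree form. In the new coordinates $G_h^*\Psi$ is the pull-back, under $(x,z)\mapsto(x,\gamma(x),z)$, of a form which is bounded by $C\sup|\Psi|$ and vanishes for $|z|\geq C$. A term which survives multiplication by $u$ contains all the $dz_a$, and hence at most $m-l$ differentials of $\gamma$. So the integral is at most
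$$C\sup|\Psi|\cdot|u|\sum_{d\leq m-l}|\wedge^dD\gamma|.$$
Finally, $D\gamma$ is $Du/|u|$ followed by an orthogonal projection. This proves (\ref{pointwise}).

Since $u\in C^{m-l}$, Theorem \ref{jacobian} now gives the bound on $\|\Theta(h)\|_{L^1}$.

Let $h_\nu\to h$ in $C^{m-l+1}$. The derivatives of the $u_\nu$ up to order $m-l$ are equicontinuous. Apply Theorem \ref{jacobian}, choosing first $N$ large and then $\eps$ small. By (\ref{pointwise}), the integral of $|\Theta(h_\nu)|$ over $\{|u_\nu|\leq2\eps\}\times\RR^l$ is then as small as we wish, uniformly in $\nu$, and the same holds for $h$. For large $\nu$ this controls the region $\{|u|<\eps\}$. Over $\{|u|\geq\eps\}$ the least singular value of $Dh_\nu$ is bounded below for large $\nu$. There the forms $\Theta(h_\nu)$ have a common bounded support and converge uniformly. \qed

\section{Products of pull-backs.}\label{S-products}
Here we prove Theorem \ref{main}. Subsection \ref{normal-form} gives a local normal form for $T_\phi$. In Subsection \ref{integral} we write down the integral which defines (\ref{monomial}) and prove its continuity. Subsection \ref{crofton-sub} evaluates it on a dense family, and Subsection \ref{proof-main} completes the proof.

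\subsection{A local normal form.}\label{normal-form}

Given linear coordinates $y=(y_0,q_1,\dots,q_{n-1})$ on $\RR^n$, write the covectors with $\xi_0>0$ as $\xi=t(1,p)$, where $t>0$ and $p\in\RR^{n-1}$. This defines a chart on $\PP_{\RR^n}$ with contact form $\alpha=dy_0+p\cdot dq$.

\begin{lemma}\label{decomposition}
For $\phi\in W_k(\RR^n)$ the form $T_\phi$ is a finite sum of forms
\begin{equation}\label{term}
w(y,p)\,\alpha\wedge dq_1\wedge\dots\wedge dq_{l-1}\wedge dp_l\wedge\dots\wedge dp_{n-1},\qquad\max(k,1)\leq l\leq n,
\end{equation}
each written in its own linear coordinates. The coordinate systems do not depend on $\phi$. The functions $w$ are smooth, vanish for $p$ outside a fixed compact set, and depend linearly and continuously on $\phi$.
\end{lemma}
{\bf Proof.} We work in one chart, and at the end multiply by a partition of unity on the sphere of directions. Use the coframe $\alpha,dq,dp$. Let $L$ be multiplication by $d\alpha$ on the exterior algebra generated by $dq,dp$. It raises the degrees in $dq$ and in $dp$ by one each. By the linear Lefschetz theorem it is bijective on forms of degree $n-2$ and surjective on forms of degree $n-1$.

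Choose $\omega$ in (\ref{forms}) of horizontal degree at least $k$. The operator $d$ preserves this property. The form $\eta$ in the Rumin correction solves $L\eta=-d\omega$ modulo $\alpha$, so its degree in $dq$ is at least $k-1$. Hence $T_\phi$ has horizontal degree at least $k$.

Write $T_\phi=\alpha\wedge B$ with $B$ a form in $dq,dp$. Its degree in $dq$ is at least $k-1$. Differentiating $\alpha\wedge T_\phi=0$ gives $LB=0$, and the same equation holds for each bihomogeneous component of $B$.

Let $U$ be the span of the $dq_a$. Up to a twist by the determinant, $L$ acts on forms of bidegree $(j,n-1-j)$ as a $GL(U)$-equivariant surjection
$$\wedge^jU\otimes\wedge^jU\to\wedge^{j+1}U\otimes\wedge^{j-1}U.$$
By Pieri's rule the source has exactly one more irreducible summand than the target. So the kernel is irreducible. It contains the form $dq_1\wedge\dots\wedge dq_j\wedge dp_{j+1}\wedge\dots\wedge dp_{n-1}$, and therefore has a basis of $GL(U)$-translates of this form. Expand the components of $B$ in such bases and put $l=j+1$. \qed

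\subsection{The main integral.}\label{integral}

Let $f=(f_1,\dots,f_s)$ and $\phi=(\phi_1,\dots,\phi_s)$ be as in Theorem \ref{main}. For $J\subset\{1,\dots,s\}$ let $Z_J$ be the total space of the bundle $\bigoplus_{i\in J}f_i^*T^*Y_i$ over $X$. It has natural maps $F_i\colon Z_J\to T^*Y_i$ for $i\in J$, and a map
$$G_J\colon Z_J\to T^*X,\qquad G_J(x,\xi)=\sum_{i\in J}df_i^*\xi_i .$$
For a compactly supported $m$-form $\Psi$ on $T^*X$ put
\begin{equation}\label{I}
I(f,\phi;\Psi)=\sum_J\int_{Z_J}\ \prod_{i\notin J}c_{\phi_i}(f_i(x))\ G_J^*\Psi\wedge\bigwedge_{i\in J}F_i^*T_{\phi_i}.
\end{equation}
The null set where some $\xi_i$ vanishes is omitted. With the orientation twists each integrand is a density, so (\ref{I}) involves no choice of coordinates. The degree of $T_{\phi_i}$ equals the rank of $f_i^*T^*Y_i$. Therefore reordering the factors together with the summands of $Z_J$ produces no sign, and (\ref{I}) is symmetric in the pairs $(f_i,\phi_i)$.

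\begin{theorem}\label{convergence}
The integrals in (\ref{I}) converge absolutely. For $\Psi$ supported in a fixed compact set, $I$ is jointly continuous in $(f,\phi,\Psi)$. If $\phi_i\in W_{k_i}(Y_i)$ and $k=\sum k_i\leq m$, then $I$ extends continuously to maps of class $C^r$, where $r=m+1-\max(k,1)$.
\end{theorem}
{\bf Proof.} By a partition of unity we may assume that $\Psi$ is supported over a coordinate cube $Q$ which each $f_i$, and hence each nearby map, sends into a chart $\RR^{n_i}$ of $Y_i$. The term $J=\emptyset$ is an integral over $Q$ and is continuous in the $C^0$-topology.

Let $J\neq\emptyset$. If $k_i\geq1$ then $c_{\phi_i}=0$, so we may assume that $J$ contains all such $i$. For each $i\in J$ replace $T_{\phi_i}$ by one term (\ref{term}), with $l=l_i$. Split the corresponding coordinates as $q=(q',q'')$ and $p=(p',p'')$, where $q',p'\in\RR^{l_i-1}$. Put
$$h^{(i)}=(y_0+p''\cdot q'',\,q')\circ f_i\colon Q\to\RR^{l_i},\qquad\eta^{(i)}=(t,tp')\in\RR^{l_i}.$$
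Then $(\eta^{(i)},p'')$ are coordinates on the half-space $\xi_0>0$. With $d_x$ denoting the differential in $x$, we have
$$df_i^*\xi_i=\sum_a\eta^{(i)}_a\,d_xh^{(i)}_a,\qquad F_i^*(\alpha\wedge dq'\wedge dp'')=d_xh^{(i)}_1\wedge\dots\wedge d_xh^{(i)}_{l_i}\wedge dp''.$$

Collect the $h^{(i)}$ into one map $h\colon Q\to\RR^l$, where $l=\sum_{i\in J}l_i\geq\max(k,1)$. Collect the $\eta^{(i)}$ into $\eta$, and the various $p''$ into one parameter $\tau$. If $l>m$, the integrand is zero. Otherwise it equals
$$W(x,\eta,\tau)\,\Theta(h)\wedge d\tau .$$
Here $W$ is, up to sign, the product of the functions $w$ and $c_{\phi_i}$ evaluated at the points $f_i(x)$, extended by zero to all $\eta\in\RR^l$. It is bounded, it vanishes for $\tau$ outside a fixed compact set, and it depends continuously on $(f,\phi)$ in the uniform norm. The map $h$ depends continuously on $(f,\tau)$ in the $C^r$-norm, and $r\geq m-l+1$. By Proposition \ref{theta} the integrand lies in $L^1$ and depends continuously on the data in the $L^1$-norm. \qed

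\subsection{A Crofton formula.}\label{crofton-sub}

\begin{proposition}\label{crofton}
Let $f_i\colon X\to\RR^{n_i}$ be smooth and let $\phi_i=\phi_{A_i,\mu_i}$. For almost every $y=(y_1,\dots,y_s)$ the set
$$P_y=\bigcap_if_i^{-1}(y_i-A_i)$$
is a submanifold with corners. If $\Psi$ represents $\psi\in\vic(X)$, then
$$I(f,\phi;\Psi)=\int\psi(P_y)\,d\mu_1(y_1)\cdots d\mu_s(y_s),$$
and the last integral converges absolutely.
\end{proposition}
{\bf Proof.} By (\ref{round-data}), $\bigwedge_{i\in J}F_i^*T_{\phi_i}$ is the pull-back of $\bigwedge_{i\in J}\mu_i$ under the map
$$E_J(x,\xi)=\big(f_i(x)+\nabla h_{A_i}(\xi_i)\big)_{i\in J}.$$
The differential of $\nabla h_{A_i}$ at $\xi_i$ has image $\xi_i^\perp$. Hence $E_J$ is a submersion at $(x,\xi)$ exactly when the covectors $df_i^*\xi_i$, $i\in J$, are linearly independent. By Sard's theorem almost every $y$ gives a regular value of every $E_J$. For such $y$ choose defining functions $\rho_i$ with $y_i-A_i=\{\rho_i\geq0\}$. The functions $g_i=\rho_i\circ f_i$ define $P_y$ and satisfy the hypothesis of (\ref{cc}).

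The forms $G_J^*\Psi\wedge\bigwedge F_i^*T_{\phi_i}$ are absolutely integrable by Theorem \ref{convergence}, and they vanish at the critical points of $E_J$. So we may integrate first along the regular fibers of $E_J$. For $i\notin J$ we insert the formula (\ref{round-data}) for $c_{\phi_i}$. This expresses $I$ as the integral over $y$ of the sum (\ref{I}) in which $c_{\phi_i}$ is replaced by $\One_{y_i-A_i}$ and $T_{\phi_i}$ by $e_{A_i}^*\delta_{y_i}$.

These are the two parts of $CC(y_i-A_i)$. By (\ref{cc}) for one function, this cycle is the direct image of $d(H(\rho_i)H(t_i))$ under $t_i\mapsto t_i\,d\rho_i$. Substituting, and using (\ref{cc}) once more, we find that the sum equals
$$\int_{X\times\RR^s}\Lambda^*\Psi\wedge S_1\wedge\dots\wedge S_s=\int_{CC(P_y)}\Psi=\psi(P_y).$$
No sign arises in the substitution, because the degree of each factor equals the rank of the bundle on which it lives. \qed

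\subsection{Proof of Theorem \ref{main}.}\label{proof-main}

{\itshape Step 1: the definition.} Let $U\subset X$ be an open set which each $f_i$ maps into a chart $\RR^{n_i}$. Suppose that $\Psi$ is compactly supported over $U$ and represents the zero valuation. By Proposition \ref{crofton}, $I(f,\phi;\Psi)=0$ when all $\phi_i$ have the form $\phi_{A,\mu}$. By density and Theorem \ref{convergence} this holds for all $\phi_i$. So $I(f,\phi;\cdot)$ defines a generalized valuation on $U$.

These generalized valuations agree on overlaps, and hence glue to an element $[f,\phi]\in\vmi(X)$. Splitting $\Psi$ by a partition of unity shows that
$$\langle[f,\phi],\psi\rangle=I(f,\phi;\Psi)$$
whenever $\Psi$ represents $\psi\in\vic(X)$. We define (\ref{monomial}) to be $[f,\phi]$. Theorem \ref{convergence} gives property (3) and all the other assertions about continuity.

{\itshape Step 2: property (1).} The statement is local. So we may assume that $X=\RR^m$ and that each $f_i$ is a linear inclusion $\RR^m\subset\RR^{n_i}$. By density we may take $\phi_i=\phi_{A_i,\mu_i}$. Restriction to $\RR^m$ is a surjective homomorphism. Therefore (\ref{convex-product}) gives
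$$(\psi\cdot f_i^*\phi_i)(K)=\int\psi\big(K\cap(y_i-A_i)\big)\,d\mu_i(y_i)$$
for all $\psi\in\vi(\RR^m)$ and convex compact $K\subset\RR^m$. Apply this $s$ times, with $\psi$ compactly supported and $K$ a large ball. We obtain
$$\int\psi\cdot\prod_if_i^*\phi_i=\int\psi(P_y)\,d\mu_1\cdots d\mu_s .$$
By Proposition \ref{crofton} this is $\langle[f,\phi],\psi\rangle$.

{\itshape Step 3: property (2).} Let $j\colon Y'\to Y$ be an immersion and let $\phi_0\in\vi(Y)$. Let $F\colon j^*T^*Y\to T^*Y$ and $G\colon j^*T^*Y\to T^*Y'$ be the natural maps. By Step 2, $[j,\phi_0]=[\mathrm{id},j^*\phi_0]$. The terms with $J=\emptyset$ on the two sides coincide, since $c_{j^*\phi_0}=c_{\phi_0}\circ j$. Hence
$$\int G^*\Psi\wedge F^*T_{\phi_0}=\int\Psi\wedge T_{j^*\phi_0}\qquad\mbox{for all }\Psi.$$
In other words, the fiber integral satisfies
\begin{equation}\label{restriction}
G_*F^*T_{\phi_0}=T_{j^*\phi_0}
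\end{equation}
almost everywhere.

In fact (\ref{restriction}) holds everywhere outside the zero section, because its left hand side is continuous there. To check this, let $\zeta\in\RR^c$ be linear coordinates along the fibers of $G$. The form $T_{\phi_0}$ is invariant under dilations of covectors and is annihilated by the radial vector field. So its coefficients containing $d\zeta_1\wedge\dots\wedge d\zeta_c$ are $O(|\zeta|^{-c-1})$, locally uniformly in the other variables, and dominated convergence applies.

Now let $f_i=j\circ f_i'$. In each term of (\ref{I}) with $i\in J$, the map $G_J$ depends on $\xi_i$ only through its restriction to $TY'$. Integrating first over $\zeta$ and using (\ref{restriction}), we obtain the corresponding term for $(f_i',j^*\phi_i)$. The terms with $i\notin J$ coincide as they stand.

{\itshape Step 4: uniqueness.} Fix an embedding $\iota\colon X\to\RR^N$. Extend $\phi_i$ from $Y_i\times\{0\}$ to a smooth valuation $\tilde\phi_i$ on $Y_i\times\RR^N$. For $\eps\neq0$ the map $f_i^\eps=(f_i,\eps\iota)$ is an immersion. Properties (1)--(3) force
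\begin{equation}\label{approx}
[f,\phi]=\lim_{\eps\to0}\ \prod_i(f_i^\eps)^*\tilde\phi_i .
\end{equation}
This proves uniqueness, and with it the theorem. \qed

\begin{remark}
If $\phi_i\in W_{k_i}$, we may take $\tilde\phi_i\in W_{k_i}$. Together with Theorem 3.1.1 of \cite{part4}, formula (\ref{approx}) then shows that (\ref{monomial}) lies in $W_k(\vmi(X))$, where $k=\sum k_i$. In particular it vanishes for $k>m$.
\end{remark}

\section{Functoriality.}\label{S-functor}
In this section we prove Theorem \ref{functor}. An element of $\ca(X)$ or $\cm(X)$ has many presentations, and we must show that the operations do not depend on the one chosen. Subsection \ref{algebra} treats $\ca$, and Subsection \ref{module} treats $\cm$.

\subsection{The algebra $\ca(X)$.}\label{algebra}

We define the product of $[f,\phi]$ and $[f',\phi']$ by joining the two lists of pairs. For a smooth map $g$ we put $g^*[f,\phi]=[f\circ g,\phi]$. Both rules are extended by linearity.

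\begin{lemma}\label{product-defined}
The product is well defined on $\ca(X)$. It extends the multiplication of generalized valuations by smooth ones.
\end{lemma}
{\bf Proof.} Let $b_\eps\in\vi(X)$ be the approximations (\ref{approx}) of $[f',\phi']$. Approximate the two parts of the joined list with independent parameters. By joint continuity we may let the parameter of $[f,\phi]$ tend to zero first. This gives
$$[f,\phi]\cdot[f',\phi']=\lim_{\eps\to0}\ b_\eps\cdot[f,\phi],$$
where the module structure of $\vmi(X)$ is used on the right. Hence a linear combination of the $[f,\phi]$ which vanishes in $\vmi(X)$ has zero product with $[f',\phi']$. By symmetry the same holds in the second factor. If $f'=\mathrm{id}$, the second list needs no approximation, which gives the last assertion. \qed

\begin{lemma}\label{submersion}
If $g\colon X\to Y$ is a submersion, $[f,\phi]\in\ca(Y)$ and $\psi\in\vic(X)$, then
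$$\langle[f\circ g,\phi],\psi\rangle=\langle[f,\phi],g_!\psi\rangle .$$
\end{lemma}
{\bf Proof.} By a partition of unity and by density we may assume that the targets of the $f_i$ are Euclidean spaces and that $\phi_i=\phi_{A_i,\mu_i}$. By Proposition \ref{crofton} both sides equal $\int\psi(g^{-1}P_y)\,d\mu_1\cdots d\mu_s$. \qed

\begin{lemma}\label{pullback-defined}
For every smooth map $g\colon X\to Y$ the map $g^*\colon\ca(Y)\to\ca(X)$ is well defined.
\end{lemma}
{\bf Proof.} Let $a$ be a formal linear combination of symbols $[f,\phi]$ whose value in $\vmi(Y)$ is zero. We must show that the value of $g^*a$ is zero. For submersions this follows from Lemma \ref{submersion}.

In general the question is local, so let $Y=\RR^n$. Consider the maps
$$g_\eps\colon X\times\RR^n\to\RR^n,\qquad g_\eps(x,z)=g(x)+\eps z.$$
They are submersions for $\eps\neq0$, so $g_\eps^*a=0$. By continuity $g_0^*a=0$. Now $g_0=g\circ\mathrm{pr}$, where $\mathrm{pr}$ is the projection to $X$. By Lemma \ref{submersion}, $\langle g^*a,\mathrm{pr}_!\psi\rangle=0$ for all $\psi\in\vic(X\times\RR^n)$. The map $\mathrm{pr}_!$ is onto $\vic(X)$: a form $\Psi$ is the image of $\pm\rho(z,\zeta)\Psi\wedge dz$, where $\rho$ is a bump function with $\int\rho(z,0)dz=1$. Hence $g^*a=0$. \qed

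Associativity, commutativity, the multiplicativity of $g^*$ and the rule $(h\circ g)^*=g^*\circ h^*$ hold already for the symbols. This proves Theorem \ref{functor}(1). Property (1) of Theorem \ref{main} and Lemma \ref{submersion} show that, on smooth valuations, we recover the operations of \cite{alesker-intgeo}.

\subsection{The module $\cm(X)$.}\label{module}

The product in $\ca$ commutes with restriction to open sets, so $\ca_c(X)$ is an ideal. Let $a\in\ca_c(X)$ and let $g\colon X\to Y$ be smooth. For $b\in\ca(Y)$ we have
$$\int a\cdot g^*b=\langle a\cdot g^*b,\psi\rangle,$$
where $\psi\in\vic(X)$ is any valuation equal to $\chi$ near the support of $a$. By Theorem \ref{main} this is a continuous function of $b\in\vi(Y)$. So $g_*a$ is indeed an element of $\vmi_c(Y)$.

\begin{lemma}\label{pairing}
The formula $\langle g_*a,b\rangle=\int a\cdot g^*b$ defines a bilinear pairing between $\cm(Y)$ and $\ca(Y)$.
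\end{lemma}
{\bf Proof.} Suppose that $\sum_\nu g_{\nu*}a_\nu=0$ in $\vmi_c(Y)$. Let $b=[f,\phi]$, with approximations $b_\eps\in\vi(Y)$ as in (\ref{approx}). Then $\sum_\nu\int a_\nu\cdot g_\nu^*b_\eps=0$ for $\eps\neq0$. By Lemma \ref{pullback-defined}, $g_\nu^*b_\eps=[f^\eps\circ g_\nu,\tilde\phi]$. Theorem \ref{main} allows us to pass to the limit, and we get $\sum_\nu\int a_\nu\cdot g_\nu^*b=0$. \qed

For $z\in\cm(Y)$, $b\in\ca(Y)$ and a smooth map $h\colon Y\to Y'$, define functionals on smooth valuations by
$$\langle b\cdot z,\phi\rangle=\langle z,b\cdot\phi\rangle,\qquad\langle h_*z,\phi'\rangle=\langle z,h^*\phi'\rangle .$$
If $z=g_*a$, these are $g_*(g^*b\cdot a)$ and $(h\circ g)_*a$. So they lie in $\cm(Y)$ and $\cm(Y')$ respectively. The module axioms and the two identities of Theorem \ref{functor}(2) follow from these expressions and from part (1). Theorem \ref{functor} is proved.

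\begin{remark}
(1) The Radon transform $\phi\mapsto q_{2*}(\gamma\cdot q_1^*\phi)$ of \cite{alesker-intgeo} is now defined for any smooth maps $q_1\colon Z\to X$ and $q_2\colon Z\to Y$ with $q_2$ proper, and any $\gamma\in\vi(Z)$. Its value on $\psi\in\vic(Y)$ is $\int\gamma\cdot q_1^*\phi\cdot q_2^*\psi$.

(2) We do not multiply two elements of $\cm(X)$. No such product can be continuous and extend transversal intersections, since the Euler characteristic of the intersection of two moving discs has a jump.
\end{remark}

\section{Comparison with constructible functions.}\label{S-constr}
This section proves Theorem \ref{constr}. Subsection \ref{closed} treats maps of closed manifolds, and Subsection \ref{general} reduces the general case to them. We write $\cf_c(X)$ for the compactly supported constructible functions. Their direct image is $(g_*\beta)(y)=\int_{g^{-1}(y)}\beta\,d\chi$, and it is functorial (\cite{kashiwara-schapira}, \S9.7). The embedding $\Xi$ is given by $\langle\Xi(\beta),\phi\rangle=\int_{CC(\beta)}\Psi$, where $\Psi$ represents $\phi$ (\cite{part4}, Subsection 8.1).

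\subsection{Analytic maps of closed manifolds.}\label{closed}

\begin{proposition}\label{closed-case}
If $M$ is a closed real analytic manifold and $g\colon M\to Y$ is analytic, then $g_*\chi=\Xi(g_*\One_M)$.
\end{proposition}
{\bf Proof.} By the Grauert--Morrey theorem there is a closed analytic embedding $j\colon Y\to\RR^n$. The map $j_*$ is injective because $j^*$ is onto, and it commutes with $\Xi$ \cite{bernig-lebovici}. So we may assume that $Y=\RR^n$.

Put $\beta=g_*\One_M$. By density it suffices to evaluate both sides on $\phi_{A,\mu}$, where $h_A$ is analytic and positive away from the origin. By Proposition \ref{crofton},
\begin{equation}\label{translative}
\langle g_*\chi,\phi_{A,\mu}\rangle=\int\chi\big(g^{-1}(y-A)\big)\,d\mu(y)=\int\Big(\int_{y-A}\beta\,d\chi\Big)d\mu(y).
\end{equation}

Consider the Lipschitz subanalytic map $\Phi(x,\xi)=x+h_A(-\xi)\nabla h_A(-\xi)$. Let $C$ be the part of $CC(\beta)$ where $h_A(-\xi)\leq1$. The boundary of $C$ is a copy of the normal cycle $N(\beta)$, and on it $\Phi$ becomes $e_A$. By Stokes' theorem
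$$\langle\Xi(\beta),\phi_{A,\mu}\rangle=\int_{N(\beta)}e_A^*\kappa=\int_C\Phi^*\mu=\int\deg(\Phi|_C,y)\,d\mu(y).$$
The fiber $\Phi^{-1}(y)$ is the graph of the differential of $\rho_y(x)=\frac12\|y-x\|_A^2$, where $\|\cdot\|_A$ is the gauge of $A$. So the degree is the intersection number of this graph with $CC(\beta)$ over the set $\{\rho_y\leq\frac12\}=y-A$.

For almost every $y$ there are no intersections over the boundary of this set, and $\beta$ is constant near $y$. For such $y$ we may smooth $\rho_y$ near its minimum without changing the intersection number. Kashiwara's index theorem (\cite{kashiwara-schapira}, \S\S9.5, 9.7) identifies this number with the integral of $\beta$ against $\chi$ over the sublevel set. Thus we obtain (\ref{translative}) again. \qed

\subsection{The general case.}\label{general}

The use of square roots in the next lemma is borrowed from the theory of algebraically constructible functions \cite{mccrory-parusinski}.

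\begin{lemma}\label{generation}
The space $\cf_c(X)$ is spanned by the functions $g_*\One_M$, where $M$ is a closed real analytic manifold and $g\colon M\to X$ is analytic.
\end{lemma}
{\bf Proof.} It is enough to treat $\One_E$, where $E$ is a subanalytic subset of a coordinate cube $[-1,1]^m$. By the theorem of Denef and van den Dries \cite{denef-dries}, $E$ is defined without quantifiers by means of restricted analytic functions and restricted division. Introduce a new variable for each term of the defining formula. Then $E$ becomes the bijective projection of a set $B\subset[-1,1]^N$ given by sign conditions on finitely many functions $\rho_\nu$, analytic near the cube. Include the inequalities $1-x_a^2\geq0$ among these conditions. We have
$$\One_{\{\rho>0\}}=\One_{\{\rho\geq0\}}-\One_{\{\rho=0\}},\qquad \One_{\{\rho\geq0\}}(x)=\tfrac12\#\{t:\ t^2=\rho(x)\}+\tfrac12\One_{\{\rho=0\}}(x).$$
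Multiplying these identities shows that $\One_B$ is a linear combination of projections of functions $\One_V$. Here each $V$ is the compact zero set of an analytic function on an open subset of a Euclidean space.

By resolution of singularities (\cite{bierstone-milman}, Theorem 1.10), finitely many blow-ups with smooth centers lying over $V$ turn the preimage of $V$ into a union of compact smooth hypersurfaces with normal crossings. By inclusion and exclusion, the indicator of this union is a combination of indicators of closed manifolds. For a single blow-up $\sigma$, with center $S\subset V$ of codimension $c$, one has
$$\sigma_*\One_{\sigma^{-1}V}=\One_V+\big(\chi(\RR\PP^{c-1})-1\big)\One_S,$$
and $S$ is a closed manifold. Descending through the blow-ups proves the lemma. \qed

{\bf Proof} of Theorem \ref{constr}. By Lemma \ref{generation} we may take $\beta=h_*\One_M$. Then $\Xi(\beta)=h_*\chi\in\cm(X)$ by Proposition \ref{closed-case}. The same proposition and Theorem \ref{functor} give
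$$g_*\Xi(\beta)=(g\circ h)_*\chi=\Xi\big((g\circ h)_*\One_M\big)=\Xi(g_*\beta).$$

Now let $X$ be smooth and $P\in\cp(X)$. Near each of its points $P$ coincides, in a suitable chart $U$, with a cube. By the first part this cube defines an element of $\cm(U)$, which we push forward to $X$. Multiply these elements by the members of a subordinate partition of unity in $\vi(X)$ and add them. The sum lies in $\cm(X)$, and it is the functional $\phi\mapsto\phi(P)$. \qed

\section{Sharpness of the exponent.}\label{S-sharp}
\setcounter{subsection}{1}\setcounter{theorem}{0}\setcounter{equation}{0}
We show that the smoothness required in Theorem \ref{main} is needed already for one factor. The case $k=0$ follows from the case $k=1$, because $W_1\subset W_0$.

\begin{theorem}\label{sharp}
Let $1\leq k\leq m$. There exist a manifold $Y$, a valuation $\phi\in W_k(Y)$ and immersions $f_N\colon\TT^m\to Y$ such that $f_N$ converges to a smooth map in $C^{m-k,\vartheta}$ for every $\vartheta<1$, while $|\int f_N^*\phi|\to\infty$.
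\end{theorem}
{\bf Proof.} Put $r=m-k+1$, and let $M\subset\RR^n$ be an embedded $r$-torus. For $\rho\in C_c^\infty(\RR^n)$ with $\int\rho(\xi)\,\xi\,d\xi=0$ define
$$\phi_1(P)=\int_{CC(P)}\rho(\xi)\langle y,\xi\rangle\,d\xi_1\wedge\dots\wedge d\xi_n .$$
This smooth valuation vanishes on points, so $\phi_1\in W_1(\RR^n)$. It is homogeneous of degree one under dilations.

We claim that $\phi_1(M)\neq0$ for suitable $M$ and $\rho$. By the area formula, $\phi_1(M)=\int\rho E_M\,d\xi$, where
$$E_M(\xi)=\sum_{y:\ (y,\xi)\in CC(M)}\pm\langle y,\xi\rangle .$$
The signs are the local degrees of the projection of $CC(M)$ to the $\xi$-space. It suffices to find $M$ for which $E_M$ is not almost everywhere linear.

Near a regular value the function $E_M$ is smooth, and its gradient is $\sum\pm y$, because $\xi\cdot dy=0$ on $CC(M)$. Choose a regular value $\xi'$ and a point $(y',\xi')\in CC(M)$. Choose another regular value $\xi''$ which is not conormal to $M$ at $y'$. Perturb $M$ slightly near $y'$, so that a smaller neighborhood of $y'$ is translated. This changes $\nabla E_M(\xi')$ and does not change $\nabla E_M(\xi'')$. So $E_M$ is non-linear for at least one of the two tori, which proves the claim.

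Represent $\phi_1$ by a form $\Psi_1$ of horizontal degree at least one. Let $Y=\TT^{k-1}\times\RR^n$, with coordinates $t$ on the torus and dual coordinates $\tau$. Let $\phi$ be given by
$$\sigma(\tau)\,dt_1\wedge\dots\wedge dt_{k-1}\wedge\Psi_1,$$
where $\sigma$ is a bump function with $\sigma(0)=1$. Then $\phi\in W_k(Y)$ and $\phi(\TT^{k-1}\times P)=\pm\phi_1(P)$.

Let $g\colon\TT^r\to M$ be a diffeomorphism, and put
$$f_N(t,z)=\big(t,\delta_N\,g(Nz)\big),\qquad\delta_N=N^{-r}\log N .$$
These maps converge to $(t,z)\mapsto(t,0)$ in $C^{r-1,\vartheta}$ for every $\vartheta<1$. Each $f_N$ is a covering of degree $N^r$ of the submanifold $\TT^{k-1}\times\delta_NM$. Hence $\int f_N^*\phi=\pm\phi_1(M)\log N$. \qed

\section{Applications to integral geometry.}\label{S-appl}
Subsection \ref{intrinsic} concerns the intrinsic volumes of a map. Subsection \ref{kinematic} proves the kinematic formula for them.

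\subsection{Intrinsic volumes of a smooth map.}\label{intrinsic}

Let $M$ be a closed $m$-manifold and let $V_k\in W_k(\RR^n)$ be the $k$-th intrinsic volume. For a smooth map $f\colon M\to\RR^n$ put $V_k(f)=\int f^*V_k$. If $f$ is an immersion, this is the $k$-th Lipschitz--Killing curvature of the induced metric.

\begin{corollary}\label{bound}
For $1\leq k\leq m$ the functional $V_k(f)$ extends continuously to $C^{m-k+1}(M,\RR^n)$, and
$$|V_k(f)|\leq C(M,n)\,\|f\|^k_{C^{m-k+1}} .$$
\end{corollary}
{\bf Proof.} The extension exists by Theorem \ref{main}. It is bounded near $f=0$ and homogeneous of degree $k$. \qed

For $m\geq3$ and $k=m-2$ this bounds the integral of the scalar curvature in terms of the $C^3$-norm of a parametrization. The bound depends on cancellation. Indeed, take the product of a fixed circle with $\eps\Sigma$, where $\Sigma$ is an embedded 2-sphere of large total absolute curvature. The integral of the absolute value of the scalar curvature is large and does not depend on $\eps$. For small $\eps$, however, any given $C^r$-norm of the parametrization is close to that of the circle.

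\subsection{The kinematic formula.}\label{kinematic}

\begin{proposition}\label{fiber-formula}
Let $f\colon X\to Y$ be smooth, let $\mu$ be a smooth density on $Y$, and let $\psi\in\vic(X)$. Then
$$\langle f^*\mu,\psi\rangle=\int_Y\psi\big(f^{-1}(y)\big)\,d\mu(y),$$
where the integral is taken over the regular values and converges absolutely.
\end{proposition}
{\bf Proof.} Here $c_\mu=0$ and $T_\mu=\pi^*\mu$, so (\ref{I}) reduces to $\int G^*\Psi\wedge f^*\mu$, with $\mu$ pulled back as a form. The integrand is absolutely integrable and vanishes over the critical points of $f$. Integrate first over the part of $f^*T^*Y$ lying above a regular fiber $f^{-1}(y)$. The map $G$ sends this part diffeomorphically onto the conormal bundle of the fiber, so the result is $\psi(f^{-1}(y))$. The sign is given by (\ref{cc}), applied to the identity $\One_{\{g=0\}}=\One_{\{g\geq0\}}+\One_{\{g\leq0\}}-1$ for each coordinate $g$ of $f-y$. \qed

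Let $\Gamma$ be the group of rigid motions of $\RR^n$, with a Haar measure. Let $c_{n,k}$ be the constants in the classical formula
$$\int_\Gamma\chi(K_1\cap\gamma K_2)\,d\gamma=\sum_{k=0}^nc_{n,k}V_k(K_1)V_{n-k}(K_2).$$
This formula holds for all compact subanalytic sets \cite{fu-94}, \cite{brocker-kuppe}, and hence by linearity for compactly supported constructible functions.

\begin{theorem}
Let $f_1\colon M_1\to\RR^n$ and $f_2\colon M_2\to\RR^n$ be arbitrary smooth maps of closed manifolds. For almost every $\gamma\in\Gamma$ the set
$$M_\gamma=\{(x_1,x_2):\ f_1(x_1)=\gamma f_2(x_2)\}$$
is a closed manifold. The function $\gamma\mapsto\chi(M_\gamma)$ is integrable, and
$$\int_\Gamma\chi(M_\gamma)\,d\gamma=\sum_{k=0}^nc_{n,k}V_k(f_1)V_{n-k}(f_2).$$
\end{theorem}
{\bf Proof.} Write $\gamma x=Rx+y$ with $R\in SO(n)$. Then $M_\gamma$ is the fiber over $y$ of the map
$$f_R(x_1,x_2)=f_1(x_1)-Rf_2(x_2),$$
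so the first assertion is Sard's theorem. By Proposition \ref{fiber-formula} the integral of $\chi(M_\gamma)$ over $y$ equals $\int f_R^*\mathrm{vol}$. By Proposition \ref{theta} the integral of $|\chi(M_\gamma)|$ over $y$ is bounded uniformly in $R$. This gives integrability.

By Theorem \ref{main} both sides of the formula are continuous in $(f_1,f_2)$. Give $M_1$ and $M_2$ real analytic structures. Analytic maps are dense in the $C^\infty$-topology, so we may assume that the $f_i$ are analytic. Put $\beta_i=f_{i*}\One_{M_i}$. Then $\chi(M_\gamma)=\int\beta_1\cdot\gamma_*\beta_2\,d\chi$, and $V_k(f_i)=V_k(\beta_i)$ by Proposition \ref{closed-case}. The assertion is now the kinematic formula for constructible functions. \qed

\end{document}
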